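# Sharp mixed-norm estimates for generalized $k$-plane transforms, and Tarry's problem in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gressman proved the unique global $L^p\to L^q$ estimate for the operator that integrates a function over graphs of polynomial maps $\mathbb R^n\to\mathbb R^k$ of degree at most $d$. We show that it is an interior point of a segment of mixed-norm estimates. We determine this segment exactly when $d\ge 2n+2$, and for each $n$ in all but finitely many cases. We also find all Lorentz-space refinements of Gressman's estimate. As an application, the convergence exponent of the singular integral in the $n$-dimensional Tarry problem is $\binom{n+d}{n+1}+n$ whenever $d\ge 2n+2$.

## 1. Introduction

Fix integers $n,k,d\ge1$. Let $\mathcal P_e$ be the space of real polynomials of degree at most $e$ on $\mathbb R^n$, with Lebesgue measure on the coefficients. Put
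$$m_e=\binom{n+e}{n},\qquad D_e=\binom{n+e}{n+1},\qquad m=m_d,\qquad D=D_d=\frac{md}{n+1}.$$
Thus $\dim\mathcal P_e=m_e$ and $\sum_{|\beta|\le e}\beta=(D_e,\dots,D_e)$. For $f$ on $\mathbb R^n\times\mathbb R^k$, define
$$Tf(u)=\int_{\mathbb R^n}f(t,u(t))\,dt,\qquad u\in(\mathcal P_d)^k .$$
We study the inequality
$$\|Tf\|_q\lesssim\|f\|_{L^r_tL^p_y}:=\Big(\int\|f(t,\cdot)\|_{L^p(\mathbb R^k)}^r\,dt\Big)^{1/r}.\tag{1}$$
Dilations in $y$ and in $t$ show that (1) requires
$$q=mp,\qquad \frac1r=1-\frac{kD}{q}.\tag{2}$$

### Previous results

The main theorem of Gressman [G1] states that $T:L^{p_0}\to L^{q_0}$, where
$$q_0=kD+m,\qquad p_0=q_0/m .$$
This is the only case of (2) with $r=p$, and his local estimates are deduced from these global ones. Interpolation with the trivial bound $L^1_tL^\infty_y\to L^\infty$ gives (1) for $q\ge q_0$. The later papers [G3, G4] extend the unmixed estimate to large classes of operators.

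More is known in degree one. For $d=1$, Christ [C1] proved the Lorentz refinement $L^{p_0,q_0}\to L^{q_0}$ for the classical transform. For $n=d=1$, (1) is dual to the Strichartz estimates for the kinetic transport equation. It holds for $q>k+1$ [CP, KT] and fails at the endpoint [BBGL]. For $d\ge2$, I know of no earlier general estimate with $q<q_0$.

### New results

Let $\nu=(\nu_0,\dots,\nu_n)$ run over the $m$ tuples of nonnegative integers with sum $d$. Define
$$\kappa=\frac1n\Big(\sum_\nu\max_j\nu_j-D\Big).$$
Clearly $\kappa\le D$, and Lemma 10 below shows that
$$\kappa\ge\frac{\sigma_n}{n}D,\qquad \sigma_n=\frac12+\dots+\frac1{n+1}.\tag{3}$$
Set
$$\tau_*=\begin{cases}1,&d\ge2n+2,\\ \min\{1,\,k\kappa/(m-n)\},&\text{otherwise,}\end{cases}\qquad q_*=q_0-\tau_*(m-n).$$
Then $\max\{m,\,kD+n\}\le q_*<q_0$.

**Theorem 1.** Assume (2), with $q<\infty$. Then (1) holds if $q>q_*$ and fails if $q\le kD+n$. In particular, if $d\ge2n+2$ or $k\kappa\ge m-n$, then (1) holds if and only if
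$$q>k\binom{n+d}{n+1}+n .$$

The condition $k\kappa\ge m-n$ holds when $d=1$, where $\kappa=1$. It holds when $n=1$, where $\kappa=\sum_{j=0}^d|j-d/2|\ge d$. By (3) it also holds when $kd\ge n(n+1)/\sigma_n$.

So Theorem 1 strictly extends Gressman's estimate for all $n,k,d$, and for each $n$ it is sharp for all but finitely many $(k,d)$. I do not determine the sharp range in the remaining cases. Some restriction is necessary: for $k=1$ and $3\le d\le n$, the threshold is not $kD+n$ (Section 8).

**Theorem 2.** For all $n,k,d$ and $1\le a,b\le\infty$, the operator $T$ maps $L^{p_0,a}$ to $L^{q_0,b}$ if and only if
$$a\le b,\qquad a\le q_0,\qquad b\ge p_0 .$$

Now let $d\ge2$, and put
$$I(P)=\int_{[0,1]^n}\exp(2\pi iP(t))\,dt$$
on the space $\{P\in\mathcal P_d:P(0)=0\}$. The *convergence exponent of Tarry's problem* is the infimum of those $q$ for which $I\in L^q$.

Arkhipov, Karatsuba and Chubarikov [AKC] found this exponent for $n=1$ and posed the problem in higher dimensions. Mockenhaupt solved the case $d=2$. Basu, Guo, Zhang and Zorin-Kranich [BGZZ] solved the case $n=2$. For $n,d\ge3$ the problem has remained open; see [BGZZ, BS]. The general bounds recorded in [BGZZ] are $D+1$ from below (Ikromov) and $nD+n$ from above [AKC].

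**Corollary 3.** If $d\ge2n+2$, then $I\in L^q$ if and only if $q>\binom{n+d}{n+1}+n$.

The new part is convergence. Divergence comes from slab examples of the kind used in [BGZZ].

### Method

We insert a weight $W^{-\tau}$ into Drury's change of variables [Dr]. The weight is a product of volumes of polynomial hulls. The main task is a stability version of Gressman's Vandermonde inequality: it improves by a definite power when a set is much smaller than its hulls.

We prove this by degenerating a basis of polynomials to monomials at $n+1$ points simultaneously. Adapted bases and degeneration to initial terms are ideas borrowed from K-stability [FO, BJ].

## 2. Notation and quoted results

Implicit constants depend on $n,k,d$ and on fixed auxiliary parameters, never on sets or functions. We write $\|P\|_Y=\sup_Y|P|$, and $\|P\|$ for the Euclidean norm of the coefficients. For $\mathbf t=(t_1,\dots,t_m)\in(\mathbb R^n)^m$ and compact $Y\subset\mathbb R^n$, put
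$$V(\mathbf t)=\det(t_i^\beta)_{i\le m,\ |\beta|\le d},\qquad \mathcal V(Y)=\max_{Y^m}|V|.$$
Also put $\Delta(x_0,\dots,x_n)=|\det(x_1-x_0,\dots,x_n-x_0)|$.

We use the following results.

**(A)** [G1, proof of Theorem 3]. For measurable $Z,Z'\subset\mathbb R^n$,
$$\int_{Z'\times Z^{m-1}}|V|^k\gtrsim|Z'|\,|Z|^{q_0-1}.$$
In particular $\mathcal V(Y)\gtrsim|Y|^D$.

**(B)** [C1; G2, Theorem 1]. For $0\le\tau<1$,
$$\int_{E^{n+1}}\Delta^{-\tau}\lesssim|E|^{n+1-\tau}.$$

**(C)** Remez inequality [BG]. If $Y\subset[-1,1]^n$ and $P\in\mathcal P_d$, then $\|P\|\lesssim|Y|^{-d}\|P\|_Y$.

**(D)** Demailly–Kollár [DK, Theorem 0.2]. Let $\varphi$ be plurisubharmonic on $\mathbb C^n$, and suppose $\exp(-2c\varphi)$ is integrable near a compact set $K$ for some $c>1$. Then $\int_K\exp(-2\psi)$ is uniformly bounded for plurisubharmonic $\psi$ sufficiently close to $\varphi$ in $L^1_{\rm loc}$.

**(E)** Yomdin–Gromov lemma [BN]. Let $\Gamma\subset[-1,1]^M$ be semialgebraic of dimension $n$, and let $N\ge1$. Then $\Gamma$ is a finite union of images of $C^N$ maps $(0,1)^n\to\Gamma$ whose derivatives of order at most $N$ are bounded by $1$. The number of maps is bounded in terms of $M$, $N$ and the complexity of $\Gamma$.

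We also use two elementary facts. First, the linear map $u\mapsto(u(t_1),\dots,u(t_m))$ has Jacobian $|V(\mathbf t)|^k$. This gives Drury's identity: for nonnegative Borel functions $w,f_1,\dots,f_m$,
$$\iint w(\mathbf t)|V(\mathbf t)|^k\prod_if_i(t_i,u(t_i))\,d\mathbf t\,du=\int w(\mathbf t)\prod_i\|f_i(t_i,\cdot)\|_1\,d\mathbf t.\tag{4}$$

Second, let $P_1,\dots,P_m$ be a basis of $\mathcal P_d$ whose coefficient matrix has determinant $\pm1$. For compact $Y$ of positive measure,
$$\mathcal V(Y)\ge\prod_i\ \inf_{c_1,\dots,c_{i-1}}\Big\|P_i+\sum_{j<i}c_jP_j\Big\|_Y.\tag{5}$$
To see this, choose $t_i\in Y$ successively to maximize $|\det(P_a(t_b))_{a,b\le i}|$, and expand in the last point.

## 3. The weight

For nonempty compact $Y\subset\mathbb R^n$ and $1\le e\le d$, define
$$H_e(Y)=\{x\in\mathbb R^n:\ |P(x)|\le2^m\|P\|_Y\ \text{ for all }P\in\mathcal P_e\},\qquad h_e(Y)=|H_e(Y)|.$$
These sets are compact, increase with $Y$, and satisfy $H_1(Y)\supset\dots\supset H_d(Y)\supset Y$. Put
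$$W(Y)=h_1(Y)\prod_{e=1}^{d-1}h_e(Y)^{m_{e+1}-m_e},\qquad W(\mathbf t)=W(\{t_1,\dots,t_m\}).$$
The function $W(\mathbf t)$ is Borel, since the condition $x\in H_e(\{t_1,\dots,t_m\})$ is closed in $(x,\mathbf t)$. An affine map of determinant $J$ multiplies $h_e$, $W$ and $|V|$ by $|J|$, $|J|^{m-n}$ and $|J|^D$ respectively.

**Proposition 4.** For $0\le\tau<1$ and measurable $E\subset\mathbb R^n$,
$$\int_{E^m}W^{-\tau}\lesssim|E|^{m-\tau(m-n)}.$$

**Proposition 5.** For $0\le\tau<\tau_*$ and measurable $Z\subset\mathbb R^n$,
$$\int_{Z^m}|V|^kW^{-\tau}\gtrsim|Z|^{q_0-\tau(m-n)}.$$

These give a restricted form of Theorem 1. Let $F\subset E\times\mathbb R^k$ be a Borel set whose slices $F_t=\{y:(t,y)\in F\}$ have measure at most $\lambda$. Apply Proposition 5 to $Z=\{t:(t,u(t))\in F\}$, which has measure $T1_F(u)$. Integrate in $u$, and use (4) and Proposition 4. With $q=q_0-\tau(m-n)$ we obtain
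$$\int(T1_F)^q\,du\lesssim\lambda^m|E|^{q-kD},\qquad q_*<q\le q_0.\tag{6}$$

**Proof of Proposition 4.** Discard the null set where $V=0$, and order the columns of the matrix $(t_i^\beta)$ by degree. By Gaussian elimination with partial pivoting, after a permutation of the points this matrix equals $LU$. Here $U$ is invertible and upper triangular, and $L$ is unit lower triangular with all $|L_{ij}|\le1$. Since $W$ is symmetric, it suffices to integrate over tuples that need no permutation.

For $P\in\mathcal P_e$, the vector $(P(t_i))_i$ equals $Lv$ for some $v$ supported on the first $m_e$ coordinates. If $|P(t_i)|\le1$ for $i\le m_e$, then $|v_i|\le2^{i-1}$, and so $|P(t_j)|\le2^m$ for all $j$. Hence every $t_j$ lies in
$$K_e:=H_e(\{t_1,\dots,t_{m_e}\}).$$
This set has positive measure, because the values at $t_1,\dots,t_{m_e}$ determine an element of $\mathcal P_e$. Also, $K_1$ contains the simplex with vertices $t_1,\dots,t_{n+1}$. By monotonicity of the hulls,
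$$W(\mathbf t)^{-\tau}\lesssim\Delta(t_1,\dots,t_{n+1})^{-\tau}\prod_{e=1}^{d-1}\ \prod_{m_e<j\le m_{e+1}}|K_e|^{-\tau}1_{K_e}(t_j).$$
Integrate in $t_m,t_{m-1},\dots,t_{n+2}$, in that order. Each integration contributes $|E\cap K_e|\,|K_e|^{-\tau}\le|E|^{1-\tau}$. Now apply (B). ∎

Sections 4–6 prove Proposition 5.

## 4. Polynomials close to monomials

**Lemma 6.** Let $\beta^1,\dots,\beta^M$ be multiindices of degree at most $d$, let $\theta_1,\dots,\theta_M\ge0$, and let
$$s>\max_{1\le l\le n}\sum_i\theta_i\beta^i_l .$$
There is $\varepsilon_0\in(0,1)$ with the following property. If $Q_i\in\mathcal P_d$ and $\|Q_i-t^{\beta^i}\|\le\varepsilon_0$ for all $i$, then every $Y\subset[-1,1]^n$ of positive measure satisfies
$$\prod_i\|Q_i\|_Y^{\theta_i}\gtrsim|Y|^s.$$

**Proof.** Choose $s'$ strictly between the displayed maximum and $s$. Let $K\subset\mathbb C^n$ be the closed polydisc of radius $2$. The function $\varphi=\frac1{s'}\sum\theta_i\log|z^{\beta^i}|$ satisfies the hypothesis of (D). The map $Q\mapsto\log|Q|$ is continuous from $\mathcal P_d\setminus\{0\}$ to $L^1_{\rm loc}(\mathbb C^n)$. So for small $\varepsilon_0$,
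$$\int_K\prod_i|Q_i|^{-2\theta_i/s'}\lesssim1.\tag{7}$$

Put $\alpha=|Y|$ and $\Phi_i=Q_i/\|Q_i\|_Y$. We will find a subset of $K$, of volume nearly $\alpha^2$, on which all the $\Phi_i$ are bounded.

Fix a large integer $N$. Apply (E) to the graph of $\Phi=(\Phi_1,\dots,\Phi_M)$ over the set
$$\{t\in[-1,1]^n:\ |\Phi_i(t)|\le1\text{ for all }i\},$$
which contains $Y$. We get $O(1)$ maps $(g,\Phi\circ g)$ with bounded $C^N$ norms, and the images of the maps $g$ cover $Y$. By the area formula, some $g$ and some $x_0$ satisfy $|\det g'(x_0)|\gtrsim\alpha$.

Let $G$ be the Taylor polynomial of degree $N$ of $g(x_0+\cdot)$. Its coefficients are $O(1)$. The coefficients of $\Phi_i\circ G$ of degree at most $N$ are Taylor coefficients of $\Phi_i\circ g$, so they are also $O(1)$. The remaining coefficients are $O(\alpha^{-d})$, by (C).

Let $B\subset\mathbb C^n$ be the ball about $0$ of radius $\rho=c\alpha^{d/N}$, with $c$ small. Then $G(B)\subset K$, and $|\Phi_i|\lesssim1$ on $G(B)$. By Bézout's theorem, each point has at most $N^n$ nondegenerate preimages under $G$. The sub-mean value inequality therefore gives
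$$|G(B)|\ge N^{-n}\int_B|\det G'|^2\gtrsim\rho^{2n}\alpha^2\gtrsim\alpha^{2+2nd/N}.$$
Restricting the integral in (7) to $G(B)$ yields
$$\prod_i\|Q_i\|_Y^{\theta_i}\gtrsim\alpha^{s'(1+nd/N)}.$$
Take $N$ so large that $s'(1+nd/N)\le s$. ∎

## 5. Two lower bounds for $\mathcal V$

The first bound improves the exponent $D$ in (A) almost to $D-\kappa$, for sets that do not concentrate near a hyperplane.

**Lemma 7.** Fix $c_1>0$ and $s>D-\kappa$. Let
$$X=\{\mathbf x\in([-1,1]^n)^{n+1}:\Delta(\mathbf x)\ge c_1\}.$$
Every compact $Y\subset[-1,1]^n$ of positive measure satisfies
$$\mathcal V(Y)\gtrsim|X\cap Y^{n+1}|^{s/(n+1)}.$$

**Proof.** Let $\mathcal O$ be the compact set of ordered orthonormal bases of $(\mathcal P_d,\|\cdot\|)$. By John's theorem, $\|\cdot\|_Y$ is comparable to a Euclidean norm, with constants depending only on $m$. Choose $\mathbf P=(P_i)\in\mathcal O$ that is also orthogonal for that norm, ordered so that
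$$\|P_1\|_Y\le\dots\le\|P_m\|_Y.\tag{8}$$
By (5), $\mathcal V(Y)\gtrsim\prod_i\|P_i\|_Y$.

*Claim.* For each $(\mathbf x,\mathbf P^0)\in X\times\mathcal O$ there are open sets $U_j\ni x_j$ and $\mathcal U\ni\mathbf P^0$, and a constant $c>0$, such that
$$\prod_i\|P_i\|_Y\ge c\prod_{j=0}^n|Y\cap U_j|^{s/(n+1)}$$
whenever $\mathbf P\in\mathcal U$ and $Y$ satisfy (8).

Assume the claim. Finitely many of the sets $U_0\times\dots\times U_n\times\mathcal U$ cover $X\times\mathcal O$. Among those with $\mathbf P\in\mathcal U$, one satisfies $\prod_j|Y\cap U_j|\gtrsim|X\cap Y^{n+1}|$. The lemma follows.

We now prove the claim. Constants may depend on $(\mathbf x,\mathbf P^0)$.

*Step 1: initial monomials.* Let $b_0,\dots,b_n$ be the barycentric coordinates of the simplex $\mathbf x$. The products $b^\nu$ with $|\nu|=d$ form a basis of $\mathcal P_d$. Choose $w\in\mathbb Z^{n+1}$ so that the weights $w\cdot\nu$ are distinct.

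By Gaussian elimination there is an invertible lower triangular matrix $L$ such that the entries of $L\mathbf P^0$ have distinct monomials of least weight, each with coefficient $1$. We may thus label these entries as
$$Q^0_\nu=b^\nu+\text{terms of larger weight},\qquad|\nu|=d .$$
Let $Q_\nu$ be the corresponding entries of $L\mathbf P$. If $Q_\nu$ is the $i$-th entry, put $\lambda_\nu=\|P_i\|_Y$. By (8) and triangularity, $\|Q_\nu\|_Y\lesssim\lambda_\nu$.

*Step 2: a chart at each vertex.* Fix $j$. Near $x_j$, use the coordinates $z=(z_l)_{l\ne j}$ defined by
$$b_l/b_j=\rho^{\,w_l-w_j}z_l,$$
where $\rho>0$ is a parameter. Then
$$\widetilde Q_\nu(z)=\rho^{\,dw_j-w\cdot\nu}\,b_j^{-d}Q_\nu$$
is a polynomial in $z$ of degree at most $d$. For $\mathbf P=\mathbf P^0$, it tends to $\prod_{l\ne j}z_l^{\nu_l}$ as $\rho\to0$.

Given $\varepsilon_0>0$, first fix $\rho$ and then $\mathcal U$ so that every $\widetilde Q_\nu$ is within $\varepsilon_0$ of this monomial for all $\mathbf P\in\mathcal U$. The point $x_j$ corresponds to $z=0$. Choose $U_j$ so small that $b_j\ge1/2$ on $U_j$ and $z$ maps $U_j$ bi-Lipschitzly into $[-1,1]^n$. Then $|\widetilde Q_\nu|\lesssim\lambda_\nu$ on $z(Y\cap U_j)$.

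*Step 3: sharing the monomials among the vertices.* Let $J(\nu)$ be the set of indices $j$ at which $\nu_j$ is maximal. Put $\theta_{j\nu}=1/\#J(\nu)$ if $j\in J(\nu)$, and $\theta_{j\nu}=0$ otherwise. Then $\sum_j\theta_{j\nu}=1$.

By symmetry, $\sum_\nu\theta_{j\nu}\nu_l$ takes the same value for all pairs $j\ne l$. Summing over these $n(n+1)$ pairs gives
$$\sum_\nu\big(d-\max_j\nu_j\big)=(n+1)D-(D+n\kappa)=n(D-\kappa).$$
So the common value is $(D-\kappa)/(n+1)$, which is less than $s/(n+1)$. Take $\varepsilon_0$ from Lemma 6 for these weights. That lemma gives, for each $j$,
$$\prod_\nu\lambda_\nu^{\theta_{j\nu}}\gtrsim|Y\cap U_j|^{s/(n+1)}.$$
Multiplying over $j$ proves the claim. ∎

The second bound uses the hulls of all degrees. Write $d_e=D_e-D_{e-1}$, with $D_0=0$, so that $\sum_{|\beta|=e}\beta=(d_e,\dots,d_e)$.

**Lemma 8.** For $\varepsilon>0$ and compact $Y\subset[-1,1]^n$ of positive measure,
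$$\mathcal V(Y)\gtrsim|Y|^\varepsilon\prod_{e=1}^dh_e(Y)^{d_e}.$$

**Proof.** Put $\alpha=|Y|$ and $w_l=A+(d+1)^l$, with $A$ a large integer. The weights $w\cdot\beta$, $|\beta|\le d$, are distinct, and monomials of larger degree have larger weight.

Among the polynomials of the form $t^\beta+(\text{terms of smaller weight})$, let $Q_\beta$ minimize $\|\cdot\|_Y$. Then $Q_\beta\in\mathcal P_{|\beta|}$ and $\|Q_\beta\|_Y\le1$. By (C), $\|Q_\beta\|\lesssim\alpha^{-d}$. By (5), $\mathcal V(Y)\ge\prod_\beta\|Q_\beta\|_Y$.

Let $\rho=c\alpha^d$ with $c$ small, and define
$$\Lambda t=(\rho^{w_1}t_1,\dots,\rho^{w_n}t_n),\qquad\widetilde Q_\beta=\rho^{w\cdot\beta}\,Q_\beta\circ\Lambda^{-1}.$$
Then $\|\widetilde Q_\beta-t^\beta\|\lesssim c$. Since $H_e(Y)\subset[-2^m,2^m]^n$, we also have $\Lambda H_e(Y)\subset[-1,1]^n$.

For $|\beta|=e$, the definition of the hull gives $|\widetilde Q_\beta|\le2^m\rho^{w\cdot\beta}\|Q_\beta\|_Y$ on $\Lambda H_e(Y)$. Apply Lemma 6 to these polynomials, with all $\theta_i=1$ and $s=d_e+\varepsilon'$. Writing $|w|=\sum w_l$, we get
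$$\rho^{|w|d_e}\prod_{|\beta|=e}\|Q_\beta\|_Y\gtrsim\big(\rho^{|w|}h_e(Y)\big)^{d_e+\varepsilon'}.$$
Since $h_e(Y)\ge\alpha$, it follows that
$$\prod_{|\beta|=e}\|Q_\beta\|_Y\gtrsim\alpha^{(d|w|+1)\varepsilon'}h_e(Y)^{d_e}.$$
Multiply over $e$ and take $\varepsilon'$ small. ∎

## 6. Proof of Proposition 5

For compact $Y$ of positive measure, put $R(Y)=\mathcal V(Y)/|Y|^D$. This quantity is affine invariant. By (A), $R(Y)\ge c_*$ for a constant $c_*>0$.

The next lemma is a polynomial version of the stopping-time argument in Christ's convexification lemma [C2].

**Lemma 9.** Given $\eta>0$, there is $c_\eta>0$ with the following property. Every compact $Z$ of positive measure has a compact subset $Y$ with $|Y|\ge|Z|/2$ such that, with $\delta(Y)=c_\eta R(Y)^{-\eta}$,
$$\big|\{t\in Y:|P(t)|\ge\|P\|_Y/(2m)\}\big|\ge\delta(Y)|Y|\quad\text{for all }P\in\mathcal P_d.\tag{9}$$

**Proof.** Start with $Y=Z$. If (9) fails for some $P$, replace $Y$ by
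$$Y'=\{t\in Y:|P(t)|\le\|P\|_Y/(2m)\}.$$
Then $|Y'|\ge(1-\delta(Y))|Y|$. Choose $x\in Y$ with $|P(x)|=\|P\|_Y$. The Lagrange interpolation identity
$$P(x)V(\mathbf t)=\sum_iP(t_i)V(t_1,\dots,t_{i-1},x,t_{i+1},\dots,t_m)$$
shows that $\mathcal V(Y')\le\mathcal V(Y)/2$. For small $c_\eta$ this gives $R(Y')\le\frac34R(Y)$.

Since $R\ge c_*$, the process stops. The sum of all the numbers $\delta(Y)$ that occur is at most $c_\eta c_*^{-\eta}\sum_{j\ge0}(3/4)^{j\eta}$. This is at most $1/2$ for small $c_\eta$. ∎

**Lemma 10.** Inequality (3) holds. Moreover, there is $\theta\in[0,1]$ such that
$$k\big(\theta\kappa+(1-\theta)D_e\big)\ge\tau_*\big(\min\{m_{e+1},m\}-n\big)\qquad(1\le e\le d).\tag{10}$$

**Proof.** Let $\xi_0,\dots,\xi_n$ be independent standard exponential random variables, and put $x=\xi/\sum\xi_j$. Then $x$ is uniform on the simplex and independent of $\sum\xi_j$. Since $\mathbb E\max\xi_j=1+\sigma_n$, we have $\mathbb E\max x_j=(1+\sigma_n)/(n+1)$.

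Given $x$, draw $\nu$ from the multinomial distribution with parameters $(d,x)$. By Dirichlet's integral, $\nu$ is uniform on its $m$ possible values. Jensen's inequality gives $\mathbb E\max\nu_j\ge d\,\mathbb E\max x_j$. Thus $\sum_\nu\max_j\nu_j\ge(1+\sigma_n)D$, which is (3).

If $d<2n+2$, then (10) holds with $\theta=1$, by the definition of $\tau_*$.

Suppose $d\ge2n+2$, and take $\theta=1/4$. Put $\phi(e)=m_{e+1}-\frac34D_e$. It suffices to prove that $\kappa\ge4\phi(e)-4n$ for all $e\ge1$. We have
$$\phi(e)-\phi(e-1)=\binom{n+e-1}{n}\Big(\frac{n(n+e)}{e(e+1)}-\frac34\Big).$$
This is positive for $e\le2n-1$ and negative for $e\ge2n$. Hence
$$\max_e\phi(e)=\phi(2n-1)=\frac{3}{2(n+1)}\binom{3n}{n}.$$
By (3) and $D\ge D_{2n+2}$, it remains to check that
$$\frac{\sigma_n}{n}\binom{3n+2}{n+1}\ \ge\ \frac6{n+1}\binom{3n}{n}-4n .$$
For $n=1,2,3,4$, the left side is at least $5,23,119,642$, and the right side equals $5,22,114,578$. For $n\ge5$, use $\sigma_n\ge4/3$ and
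$$\binom{3n+2}{n+1}=\frac{(3n+1)(3n+2)}{(n+1)(2n+1)}\binom{3n}n\ge\frac{9n}{2(n+1)}\binom{3n}{n}.\qquad∎$$

**Proof of Proposition 5.** By inner regularity we may assume that $Z$ is compact and has positive measure. Fix a small $\eta>0$ and take $Y$ from Lemma 9. By affine invariance we may assume that $(0,\mathbf e_1,\dots,\mathbf e_n)$ lies in $Y^{n+1}$ and maximizes $\Delta$ there. Then $Y\subset[-1,1]^n$. Write
$$\alpha=|Y|,\qquad R=R(Y),\qquad\delta=\delta(Y),\qquad B_e=h_e(Y)/\alpha .$$
Thus $\alpha^{-1}\gtrsim B_1\ge\dots\ge B_d\ge1$.

Start from a tuple maximizing $\Delta$, or $|V|$, and apply (9) in one variable at a time. By Fubini's theorem,
$$\big|\{\mathbf x\in Y^{n+1}:\Delta(\mathbf x)\ge(2m)^{-n-1}\}\big|\ge(\delta\alpha)^{n+1},\tag{11}$$
$$\big|\{\mathbf t\in Y^m:|V(\mathbf t)|\ge(2m)^{-m}\mathcal V(Y)\}\big|\ge(\delta\alpha)^m.\tag{12}$$

Lemma 7 and (11) give $\mathcal V(Y)\gtrsim(\delta\alpha)^{D-\kappa+\eta}$. For $\eta\le\kappa/2$ this implies
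$$R^{1+D\eta}\gtrsim\alpha^{-\kappa+\eta}.$$
In particular $\alpha^{-1}\lesssim R^C$. Here and below, the exponents $C$ depend only on $n$ and $d$. Lemma 8 gives $R\gtrsim\alpha^\eta\prod_eB_e^{d_e}$. Absorbing the factors $\alpha^\eta$ into powers of $R$, we obtain
$$R^{1+C\eta}\gtrsim B_1^\kappa\qquad\text{and}\qquad R^{1+C\eta}\gtrsim\prod_eB_e^{d_e}.$$
With $\theta$ from Lemma 10, it follows that
$$R^{k(1+C\eta)}\gtrsim B_1^{k\theta\kappa}\prod_eB_e^{k(1-\theta)d_e}.\tag{13}$$

Now put
$$\Pi=\frac{W(Y)}{\alpha^{m-n}}=B_1\prod_{e=1}^{d-1}B_e^{m_{e+1}-m_e}.$$
In $\Pi$, the exponents of $B_1,\dots,B_e$ sum to $\min\{m_{e+1},m\}-n$. On the right side of (13) they sum to $k(\theta\kappa+(1-\theta)D_e)$. The sequence $\log B_e$ is nonnegative and nonincreasing. So (10) and summation by parts give
$$\Pi^{\tau_*}\lesssim R^{k(1+C\eta)}.$$

Finally, $W(\mathbf t)\le W(Y)$ on $Y^m$. By (12),
$$\int_{Z^m}|V|^kW^{-\tau}\gtrsim(\delta\alpha)^m(R\alpha^D)^k(\alpha^{m-n}\Pi)^{-\tau}\gtrsim\alpha^{q_0-\tau(m-n)}\,R^{\,k-m\eta-k(1+C\eta)\tau/\tau_*}.$$
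Since $\tau<\tau_*$, the exponent of $R$ is positive for small $\eta$. As $R\ge c_*$ and $\alpha\ge|Z|/2$, the proposition follows. ∎

## 7. From sets to functions

Fix $q\in(q_*,\infty)$, and let $p,r$ be given by (2). Note that $1\le p,r\le q$.

Let $f\ge0$ be a Borel function in $L^r_tL^p_y$. For $a,b\in\mathbb Z$, put
$$F_a=\{2^{a-1}<f\le2^a\},\qquad E_{ab}=\{t:2^{b-1}<|(F_a)_t|\le2^b\},$$
$$F_{ab}=F_a\cap(E_{ab}\times\mathbb R^k),\qquad c_{ab}=2^a\,2^{b/p}|E_{ab}|^{1/r}.$$

**Proposition 11.** $\|Tf\|_q\lesssim\big(\sum_{a,b}c_{ab}^q\big)^{1/q}$.

**Proof.** By Fubini's theorem, changing $f$ on a null set changes $Tf$ only on a null set. By monotone convergence it therefore suffices to treat finite sums $\sum2^a1_{F_{ab}}$ in which every $|E_{ab}|>0$.

*Step 1: reindexing.* Assign to each term the index $i=(b,b')\in\mathbb Z^2$, where $2^{b'-1}<|E_{ab}|\le2^{b'}$. List the terms with a given index in decreasing order of $a$. The number $c_{ab}$ for the $j$-th term is $O(2^{-j})$ times that for the first. By the triangle inequality in $j$, we may assume that each index $i$ belongs to at most one term.

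Write $F_i$ and $c_i$ for the set and the number attached to that term, and put
$$\lambda_i=2^b,\qquad\mu_i=2^{b'},\qquad N_i=\lambda_i^m\mu_i^{-kD},\qquad G_{il}=\{T1_{F_i}>2^{-l}\mu_i\}.$$
We have $T1_{F_i}\le\mu_i$ and $\mu_iN_i^{1/q}=\lambda_i^{1/p}\mu_i^{1/r}$. Hence
$$Tf\lesssim\sum_{l\ge1}2^{-l}S_l,\qquad S_l=\sum_ic_iN_i^{-1/q}1_{G_{il}}.$$

*Step 2: overlaps.* Fix $q_1$ with $q_*<q_1<\min\{q,q_0\}$. By (6),
$$|G_{il}|\lesssim2^{lq_1}N_i.\tag{14}$$
Next, (A) and (4) give $\int T1_{F'}\,(T1_F)^{q_0-1}\lesssim|F'||F|^{m-1}$ for all $F,F'$. Therefore
$$|G_{il}\cap G_{i'l}|\lesssim2^{lq_0}\,\frac{\lambda_{i'}}{\lambda_i}\,N_i .$$
Put $x=\log_2(\lambda_{i'}/\lambda_i)$ and $y=\frac12\log_2(N_{i'}/N_i)$. The last two bounds, together with the same bounds with $i$ and $i'$ exchanged, give
$$\frac{|G_{il}\cap G_{i'l}|}{(N_iN_{i'})^{1/2}}\lesssim2^{lq_0-\max\{|y|,|x-y|\}}\le2^{lq_0-c|i-i'|}.\tag{15}$$
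The last inequality holds because $(x,y)$ is an invertible linear function of $i'-i$.

*Step 3: summation.* Fix an integer $K\ge\max\{q,2\}$. Using $(\sum x_i)^q\le(\sum x_i^{q/K})^K$, we get
$$\|S_l\|_q^q\le\sum_{i_1,\dots,i_K}\Big(\prod_jc_{i_j}^{q/K}\Big)\frac{|G_{i_1l}\cap\dots\cap G_{i_Kl}|}{\prod_jN_{i_j}^{1/K}}.$$
Let $L$ be the diameter of $\{i_1,\dots,i_K\}$. By (14), the fraction is $O(2^{lq_1})$. Applying (15) to a pair at distance $L$, and (14) to the other indices, shows that it is also $O(2^{lq_0-2cL/K})$. Finally, $\prod_jc_{i_j}^{q/K}\le\sum_jc_{i_j}^q$. Summing over the indices gives
$$\|S_l\|_q^q\lesssim l^{2K}2^{lq_1}\sum_ic_i^q.$$
Since $q_1<q$, we conclude that $\sum_l2^{-l}\|S_l\|_q\lesssim(\sum c_i^q)^{1/q}$. ∎

**Proof of the estimate in Theorem 1.** We have $c_{ab}\approx\|f1_{F_{ab}}\|_{L^r_tL^p_y}$. The sets $F_{ab}$ are disjoint and $p,r\le q$. So Minkowski's inequality gives $(\sum c_{ab}^q)^{1/q}\lesssim\|f\|_{L^r_tL^p_y}$. Now apply Proposition 11. ∎

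**Proof of Theorem 2.** Take $q=q_0$ in Proposition 11. Then $c_{ab}\approx2^a|F_{ab}|^{1/p_0}$, so
$$\sum_{a,b}c_{ab}^{q_0}\lesssim\sum_a\big(2^a|F_a|^{1/p_0}\big)^{q_0}\lesssim\|f\|_{L^{p_0,q_0}}^{q_0}.$$
Thus $T:L^{p_0,q_0}\to L^{q_0}$.

Next choose $q_*<q_1<q_0<q_2<\infty$, with corresponding exponents $p_j,r_j$. Define $\theta$ by $1/q_0=(1-\theta)/q_1+\theta/q_2$. By (2), both $1/p$ and $1/r$ are affine functions of $1/q$, and both equal $1/p_0$ at $q=q_0$. The Lions–Peetre formula [Tr, §1.18.4] therefore gives
$$\big(L^{r_1}(L^{p_1}),L^{r_2}(L^{p_2})\big)_{\theta,p_0}=L^{p_0}\big((L^{p_1},L^{p_2})_{\theta,p_0}\big)=L^{p_0}(\mathbb R^{n+k}).$$
So Theorem 1 yields $T:L^{p_0}\to L^{q_0,p_0}$.

Interpolating these two bounds [BL, Theorem 5.3.1] gives $T:L^{p_0,c}\to L^{q_0,c}$ for $p_0\le c\le q_0$. Sufficiency follows by taking $c=\max\{a,p_0\}$.

For necessity, let $F=[0,\rho]^n\times(y_0+[-\sigma,\sigma]^k)$. Let $G$ be the set of $u$ such that, in each component of $u-y_0$, the coefficient of $t^\beta$ is at most $\sigma\rho^{-|\beta|}/m$ in absolute value. Then
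$$|F|\approx\rho^n\sigma^k,\qquad|G|\approx\sigma^{km}\rho^{-nkD},\qquad T\big(|F|^{-1/p_0}1_F\big)\gtrsim|G|^{-1/q_0}1_G.$$
The measures $|F|$ and $|G|$ can be prescribed independently. By varying $y_0$, choose $J$ such pairs with the $F_j$ disjoint and the $G_j$ disjoint. Test the estimate on $\sum_j|F_j|^{-1/p_0}1_{F_j}$:

- $|F_j|=|G_j|=2^j$ gives $J^{1/b}\lesssim J^{1/a}$;
- $|F_j|=2^j$ and $|G_j|=1$ give $J^{1/q_0}\lesssim J^{1/a}$;
- $|F_j|=1$ and $|G_j|=2^j$ give $J^{1/b}\lesssim J^{1/p_0}$.

Letting $J\to\infty$ gives the three conditions. ∎

## 8. Sharpness and Tarry's problem

In this section write $t=(t_1,t')\in\mathbb R\times\mathbb R^{n-1}$. Let $\ell(t')$ range over a small ball about the constant $1/2$ in the $n$-dimensional space of affine functions, so that $1/4\le\ell\le3/4$ on $[0,1]^{n-1}$. Fix $\varepsilon\in(0,1/4]$, and let $Q$ range over the polynomials
$$Q(s,t')=s^d+\sum_{|\beta|\le d,\ \beta_1\ne d-1}c_\beta\,(s,t')^\beta,\qquad|c_\beta|\le\varepsilon.$$
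For dyadic $\rho\le1/4$, let $\Sigma_\rho$ be the set of all the polynomials
$$P(t)=Q\big((t_1-\ell(t'))/\rho,\ t'\big).$$

The coefficient $A$ of $t_1^d$ in $P$ lies in $[\frac34\rho^{-d},\frac54\rho^{-d}]$, so the sets $\Sigma_\rho$ are disjoint. The coefficient of $t_1^{d-1}$ is $-dA\,\ell(t')$, so $P$ determines $\ell$. Given $A$ and $\ell$, the other coefficients fill a volume-preserving affine image of a box with sides $2\varepsilon\rho^{-\beta_1}$, where $\beta_1\le d-2$. Hence
$$|\Sigma_\rho|\approx\rho^{-d}\cdot\rho^{-dn}\cdot\rho^{-(D-d-n(d-1))}=\rho^{-D-n}.\tag{16}$$

**Proof of the failure statement in Theorem 1.** Let $f$ be the indicator function of $[0,1]^n\times[-2m,2m]^k$. Take $u_1\in\Sigma_\rho$, with its associated $\ell$. For $2\le j\le k$, take
$$u_j=Q_j\big((t_1-\ell(t'))/\rho,\ t'\big),$$
where $Q_j\in\mathcal P_d$ has coefficients in $[-1,1]$. Each such $u_j$ ranges over a set of measure $\approx\rho^{-D}$.

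All components of $u$ are bounded by $2m$ on the part of the unit cube where $|t_1-\ell(t')|\le\rho$. So $Tf\ge\rho$ on a set of measure $\gtrsim\rho^{-kD-n}$, and these sets are disjoint for different $\rho$. Therefore $Tf\notin L^q$ for $q\le kD+n$. ∎

**Remark.** Let $k=1$. For the same $f$, we have $Tf(AP)\gtrsim1/A$ whenever $A\ge1$ and $P$ is close to $t_1-\frac12$. So $q>m$ is also necessary. Since $m>D+n$ for $3\le d\le n$, the hypothesis $d\ge2n+2$ in the sharp statement cannot be lowered by much more than a factor of two.

**Proof of Corollary 3.** The stationary set estimate [BGZZ, Theorem 1.1] states that
$$|I(P)|\lesssim\sup_{c\in\mathbb R}\big|\{t\in[0,1]^n:c\le P(t)\le c+1\}\big|.$$
Take $k=1$ and $F=[0,1]^n\times[0,2]$. For each $c$, the measure on the right is at most $T1_F(P+v)$ for every $v\in[-c,1-c]$. Hence
$$|I(P)|^q\lesssim\int_{\mathbb R}T1_F(P+v)^q\,dv .$$
Integrating in $P$ gives $\|I\|_q\lesssim\|T1_F\|_q$. By Theorem 1, this is finite for $q>D+n$.

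For divergence, let $P\in\Sigma_\rho$. Then
$$I(P)=\rho\int_{[0,1]^{n-1}}\int_{-\ell(t')/\rho}^{(1-\ell(t'))/\rho}\exp(2\pi iQ(s,t'))\,ds\,dt'.$$
For large $M$, van der Corput's first derivative test shows that the region $|s|\ge M$ contributes $O(1/M)$ to the inner integral, uniformly in $Q$ and $t'$.

Choose $M$ large, then $\varepsilon$ small, and let $\rho\le1/(4M)$. The inner integral is then uniformly close to $\int_{\mathbb R}\exp(2\pi is^d)\,ds$. This number is nonzero, since its real part is $2(2\pi)^{-1/d}\Gamma(1+1/d)\cos(\pi/2d)$. Thus $|I|\gtrsim\rho$ on $\Sigma_\rho$.

Deleting the constant term of $P$ does not change $|I(P)|$. It maps the sets $\Sigma_\rho$ to disjoint sets, with fibres of length $2\varepsilon$. By (16) these sets have measure $\approx\rho^{-D-n}$. Therefore
$$\|I\|_q^q\gtrsim\sum_\rho\rho^{\,q-D-n},$$
which diverges for $q\le D+n$. ∎
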